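\documentclass[12pt,a4paper]{amsart}

\usepackage[left=3.3cm,right=3.3cm,top=4cm,bottom=4cm]{geometry}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Pic}{Pic}

\newcommand{\IZ}{\mathbb{Z}}
\newcommand{\IQ}{\mathbb{Q}}
\newcommand{\IQbar}{\overline{\mathbb{Q}}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\IC}{\mathbb{C}}
\newcommand{\IP}{\mathbb{P}}
\newcommand{\caO}{\mathcal{O}}
\newcommand{\caX}{\mathcal{X}}
\newcommand{\hhat}{\widehat{h}}
\newcommand{\bu}{\mathbf{u}}

\begin{document}

\title[Unlikely Specializations and Small Points]{Unlikely Specializations and the Relative Bogomolov Conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

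\begin{abstract}
We prove the relative Bogomolov conjecture for every section of an abelian scheme that has a full chain of unlikely specializations ending in a point of positive height. The result applies to bases of any dimension smaller than that of the fibers, and it requires no extra endomorphisms. For a simple family over a curve, it suffices that the section is non-torsion in the abelian part of one degenerate fiber. We also prove Zhang's conjecture on regulators of specializations for all groups of sections that inject into the abelian parts of the degenerate fibers. The proofs use interpolation determinants and the product formula on the function field of the base.
\end{abstract}

\maketitle

In what follows, $K$ denotes a number field, $X$ a geometrically irreducible quasi-projective $K$-variety of dimension $d$, and $A \rightarrow X$ an abelian scheme of relative dimension $g$. We write $\hhat: A(\IQbar) \rightarrow \IR$ for the fiberwise N\'eron-Tate height of a symmetric, relatively ample line bundle, and $h: X(\IQbar) \rightarrow \IR$ for the Weil height of a projective immersion. Our subject is the following conjecture.

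\textbf{Relative Bogomolov conjecture (RBC).} \textit{Let $\sigma: X \rightarrow A$ be a section whose multiples are Zariski-dense in $A$. If $d<g$, then there exists $\varepsilon>0$ such that the points $x \in X(\IQbar)$ with $\hhat(\sigma(x)) < \varepsilon$ are not Zariski-dense in $X$.}

For simple families over curves, this goes back to Zhang \cite[Section 4]{ZhangICM}. Dimitrov, Gao, and Habegger \cite[Conjecture 1.2]{DGH} stated the general conjecture for subvarieties of abelian schemes. Their version reduces to the one above by pulling the abelian scheme back to the subvariety.

Much more is known for points of height zero than for points of small height. The relative Manin-Mumford conjecture was proven by Masser and Zannier \cite{MZ} for curves and by Gao and Habegger \cite{GH} in general. Proofs of the Zilber-Pink conjecture for mixed Shimura varieties have also been announced (see the introduction of \cite{DO}). None of these statements bounds the height of a non-torsion point from below.

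Concerning (RBC) itself, constant families are covered by the theorems of Ullmo \cite{Ullmo} and Zhang \cite{Zhang98}. Fibered products of elliptic families were treated by DeMarco and Mavraki \cite{DM1} for $d=1$ and by K\"uhne \cite{Kuehne2} for all $d$. The latter proof rests on the equidistribution theorem of \cite{Kuehne}, which was motivated by (RBC) and also gave the uniform Bogomolov conjecture for curves. All of these arguments compare the equilibrium measures of two different heights. If $X$ is a curve and $A$ is non-isotrivial with endomorphism ring $\IZ$, there is no second height to compare with, and we know of no published case of (RBC) in that situation.

We use a single height and study how the section specializes. Let $F$ be an infinite, finitely generated field of any characteristic, and let $\sigma$ be an $F$-rational point of an abelian variety. We write $\rho(\sigma)$ for the dimension of the Zariski closure of $\IZ\sigma$. Let $w$ be a divisorial valuation of a finite extension of $F$, with infinite residue field $k$, at which the abelian variety has semistable reduction. The identity component of the special fiber of the N\'eron model is an extension of an abelian variety $B$ over $k$ by a torus. Some positive multiple of $\sigma$ reduces into this component, and we call its image $\sigma^\prime \in B(k)$ a \textit{specialization} of $\sigma$. The specialization is \textit{unlikely} if
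\begin{equation*}
\rho(\sigma^\prime) < \rho(\sigma).
\end{equation*}
This happens when the abelian variety generated by $\sigma$ degenerates at $w$, and also when $\sigma$ acquires a new linear relation at $w$.

In Section \ref{section:heights}, we attach to $\sigma$ a real number $\vol(\sigma) \geq 0$, the top self-intersection number of its N\'eron-Tate height. We say that $\sigma$ is \textit{big} if $\vol(\sigma)>0$. Over a global field, this means that $\sigma$ has positive N\'eron-Tate height. Our main result lifts bigness from a specialization to the original point.

\begin{theorem}
\label{theorem:main}
Let $\sigma$ be a rational point of an abelian variety over a finitely generated field. If some unlikely specialization of $\sigma$ is big, then $\sigma$ is big.
\end{theorem}

A section of $A \rightarrow X$ is a point over $K(X)$, and $d$ successive specializations lead from $K(X)$ to a global field. We obtain the following case of (RBC), with a lower bound that grows with the height of the parameter.

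\begin{theorem}
\label{theorem:rbc}
Let $\sigma$ be a section of $A \rightarrow X$. Assume that there is a chain $\sigma = \sigma_d, \sigma_{d-1}, \dots, \sigma_0$ in which each $\sigma_{i-1}$ is an unlikely specialization of $\sigma_i$ and $\sigma_0$ has positive N\'eron-Tate height. Then there exist $c_1>0$ and a dense open subset $U \subseteq X$ such that
\begin{equation}
\label{equation:gap}
\hhat(\sigma(x)) \geq c_1 \max \{1, h(x)\} \quad \text{for all } x \in U(\IQbar).
\end{equation}
\end{theorem}

The inequalities $0<\rho(\sigma_0)<\dots<\rho(\sigma_d) \leq g$ force $d<g$, which is the hypothesis of (RBC). The valuations in the chain may have positive residue characteristic. Here are three situations in which the hypothesis can be read off from the geometry over $\IQbar$.

\begin{theorem}
\label{theorem:criteria}
The conclusion of Theorem \ref{theorem:rbc} holds in each of the following cases.
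\begin{enumerate}
\item[(a)] The pair $(A,\sigma)$ extends to a semiabelian scheme $G$ with a section over an irreducible variety $Y_d$ that contains $X$ as an open subset. There are irreducible subvarieties $Y_0 \subset Y_1 \subset \dots \subset Y_d$ with $\dim(Y_i)=i$ such that the abelian parts $B_i$ of $G$ at their generic points satisfy
\begin{equation*}
0<\dim(B_0)<\dots<\dim(B_d),
\end{equation*}
and $\sigma(Y_0)$ generates a Zariski-dense subgroup of $G_{Y_0}$.
\item[(b)] We have $d=1$, the multiples of $\sigma$ are Zariski-dense in $A$, and some non-torsion value $\sigma(x_0)$, $x_0 \in X(\IQbar)$, lies in a proper algebraic subgroup of its fiber.
\item[(c)] We have $d=1$, and the generic fiber of $A$ is geometrically simple. It is the Jacobian of the generic fiber of a flat projective family of curves $C \rightarrow Y$ over a smooth curve $Y \supseteq X$, and $\sigma$ is given by a line bundle $M$ on $C$. Some geometric fiber of $C$ is integral and singular, and the pullback of $M$ to its normalization is non-torsion.
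\end{enumerate}
\end{theorem}

For example, take an irreducible curve of arithmetic genus $g$ with $d<g$ nodes and a $d$-parameter family that smooths the nodes independently. Part (a) applies to every line bundle of degree zero on the family that generates a Zariski-dense subgroup of the generalized Jacobian of the nodal curve. This includes the extremal case $d=g-1$ of (RBC) for every $g$.

To illustrate (c), let $g \geq 3$ and consider the curves $y^2 = x^{2g+1}+x+t$. The right-hand side has symmetric Galois group over $\IQbar(t)$, so the generic Jacobian has endomorphism ring $\IZ$ by \cite{Zarhin}. The normalization of a nodal member has genus $g-1 \geq 2$ and thus contains only finitely many torsion points \cite{Raynaud}. Hence, for all but finitely many $a \in \IQbar$, there is an $\varepsilon>0$ such that the class of
\begin{equation*}
[(a,\sqrt{a^{2g+1}+a+t})]-[\infty]
\end{equation*}
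has height less than $\varepsilon$ for only finitely many $t \in \IQbar$.

Zhang's conjecture in \cite{ZhangICM} concerns groups of sections. It predicts that their regulator is bounded away from zero in all but finitely many fibers. DeMarco and Mavraki \cite{DM2} studied the analogue for products of elliptic families. In the next theorem, a \textit{degenerate place} is a point of the smooth compactification of the curve $X$ at which $A$ does not have potentially good reduction.

\begin{theorem}
\label{theorem:zhang}
Assume that $X$ is a smooth curve and that the generic fiber of $A$ is geometrically simple. Let $\Lambda$ be a finitely generated torsion-free group of sections, and let $\Vert \cdot \Vert$ be a norm on $\Lambda \otimes \IR$. Assume that every non-zero element of $\Lambda$ has a non-torsion specialization at some degenerate place. Then there exist $c_2>0$ and a finite set $E \subset X(\IQbar)$ such that
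\begin{equation*}
\hhat(\sigma(x)) \geq c_2 \Vert \sigma \Vert^2 \max\{1,h(x)\}
\end{equation*}
for all $\sigma \in \Lambda$ and all $x \in X(\IQbar) \setminus E$. In particular, the regulator of $\Lambda$ at $x$ is bounded away from zero outside $E$.
\end{theorem}

For parameters $x$ of large height, the inequality follows from Silverman's limit formula \cite{Silverman}. Injectivity of specialization outside a finite set is proven in \cite{BCGT} without any assumption on degenerate places. What Theorem \ref{theorem:zhang} adds is a height gap for the parameters of bounded height and unbounded degree.

We do not prove (RBC) in full. Over a curve, for instance, our method gives nothing for a section all of whose unlikely specializations have height zero. A totally degenerate fiber is of no use to us, because its abelian part is trivial.

Let us outline the proof of Theorem \ref{theorem:main} in the case where $\sigma$ generates the abelian variety. Following Moriwaki \cite{Moriwaki}, a tuple of nef hermitian line bundles on a model of $F$ defines a product formula on $F$. In it, the weight of a prime divisor is the height of that divisor. We use line bundles that approximate the N\'eron-Tate height of $\sigma$ itself. If $\vol(\sigma)=0$, two things happen in the limit:
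\begin{itemize}
\item[(i)] all multiples of $\sigma$ have height zero, and
\item[(ii)] the place $w$ keeps a positive weight, because $\sigma^\prime$ is big.
\end{itemize}
As the specialization is unlikely, the multiples of $\sigma$ occupy only a small part of the $w$-adic abelian variety. A non-zero interpolation determinant formed with them is therefore very small at $w$, and this contradicts the product formula. By (i), arbitrarily large multiples cost nothing. So Zariski-density is enough to make the determinant non-zero, and no zero estimate is needed.

The principle that small points cannot cluster at a place is well known. It underlies the work of Hindry and Silverman \cite{HS}, Gubler \cite{Gubler}, and Looper and Yap \cite{LY} at places of bad reduction. Its formulation by determinants is taken from the dynamical Green's functions of Baker \cite{Baker} and Looper \cite{Looper}. That one parameter can decide (RBC) is visible, for two elliptic factors, in the rigidity theorems of \cite{DM1,DM2}. Our limits of intersection numbers are special cases of those of Yuan and Zhang \cite{YZ}, but we work with approximating projective heights as in \cite{Kuehne}.

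\textbf{Notation and conventions.} \textit{Constants.} The symbols $c_1,c_2,\dots$ denote positive real numbers, and $a \ll b$ means that $a \leq cb$ for some constant $c>0$. No constant depends on the polarization $\bu$ introduced in Section \ref{section:heights}.

\textit{Fields.} A \textit{model} of a finitely generated field $F$ is a normal, integral, projective $\IZ$-scheme with function field $F$. In characteristic $p$, it is a variety over $\mathbb{F}_p$. A valuation $w$ is \textit{divisorial} if it is the order of vanishing along a prime divisor of some model. We set $|a|_w = \exp(-\ord_w(a))$ and write $\IC_w$ for a completed algebraic closure of the completion of $F$ at $w$.

\textit{Projective spaces.} The image of a pair of points $y,z$ under the Segre embedding is written $y \otimes z$.

\textit{N\'eron models.} Over a discrete valuation ring, N\'eron models are quasi-projective \cite[Section 6.4]{BLR}. A semiabelian scheme with abelian generic fiber is the identity component of the N\'eron model. In particular, this component commutes with extensions of discrete valuation rings in the semistable case. Semistability passes to abelian subvarieties. For these facts, see \cite[Section 7.4]{BLR}.

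\section{Heights}
\label{section:heights}

In this section, $F$ is a finitely generated field whose models have dimension $d+1 \geq 1$. We recall the heights of \cite{Moriwaki} and keep track of how the error terms depend on the polarization.

\subsection{Intersection numbers}
Let $u_0,\dots,u_d$ be $F$-points of projective spaces. They extend to morphisms on a suitable model $\caX$. Endow $\caO(1)$ with the Fubini-Study metric and set
\begin{equation*}
\langle u_0,\dots,u_d \rangle = u_0^\ast \overline{\caO}(1) \cdots u_d^\ast \overline{\caO}(1).
\end{equation*}
In characteristic $p$, this is $\log p$ times the geometric intersection number over $\mathbb{F}_p$. These numbers do not depend on $\caX$. They are symmetric, non-negative, and additive with respect to $\otimes$ in each entry. A finite extension of $F$ multiplies them by its degree. We refer to \cite[Sections 2 and 3]{BGS} and \cite{Moriwaki} for these properties.

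A \textit{polarization} of $F$ is a $d$-tuple $\bu = (u_1,\dots,u_d)$ of such points. It defines the height $h_\bu(y) = \langle y,u_1,\dots,u_d \rangle$. Choose a model $\caX$ on which $y=(y_0:\dots:y_N)$ and the $u_i$ are morphisms. The induction formula for intersection numbers reads
\begin{equation}
\label{equation:height}
h_\bu(y) = \int \log \Vert (y_0,\dots,y_N) \Vert_v \, d\mu_\bu(v).
\end{equation}
Here, $\mu_\bu$ is the following non-negative measure on places $v$ of two kinds.
\begin{itemize}
\item[(i)] The prime divisors $w$ of $\caX$. The norm $\Vert \cdot \Vert_w$ is the maximum norm, and
\begin{equation}
\label{equation:weight}
\mu_\bu(w) = \langle \overline{u}_1,\dots,\overline{u}_d \rangle
\end{equation}
is the intersection number of the reductions of the $u_i$, computed over the residue field $k$ of $w$. If $d=0$, it is $\log \# k$.
\item[(ii)] The points of $\caX(\IC)$. The norm $\Vert \cdot \Vert_v$ is the euclidean norm of the values at $v$, which is defined almost everywhere. The measure is the product of the pulled-back Fubini-Study forms.
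\end{itemize}
For $N=0$, equation \eqref{equation:height} is the product formula $\int \log |a|_v \, d\mu_\bu(v) = 0$ for $a \in F^\times$. Each application below involves only finitely many points and at most one prescribed valuation, and we choose $\caX$ to accommodate all of them.

Fix generators $t_1,\dots,t_s$ of the field $F$ and set $e = (1:2:t_1:\dots:t_s)$. With these coordinates, $\Vert e \Vert_v \geq 1$ at all places and $\Vert e \Vert_v \geq 2$ at the archimedean ones. Consequently, every $a \in \IZ[t_1,\dots,t_s]$ satisfies
\begin{equation}
\label{equation:coefficients}
\log \max\{1,|a|_v\} \ll_a \log \Vert e \Vert_v
\end{equation}
uniformly in $v$. In particular, $h_\bu(y) \ll_y h_\bu(e)$ for every fixed point $y$.

\begin{lemma}
\label{lemma:functoriality}
Let $Y \subseteq \IP^N_F$ be a locally closed subvariety, and let $f,f^\prime$ be morphisms from $Y$ to projective spaces. The following estimates hold uniformly in $y \in Y(F)$ and $\bu$.
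\begin{enumerate}
\item[(a)] $h_\bu(f(y)) \ll h_\bu(y) + h_\bu(e)$.
\item[(b)] If $Y$ is projective and $f^\ast \caO(1) \cong (f^\prime)^\ast \caO(1)$, then
\begin{equation*}
|h_\bu(f(y)) - h_\bu(f^\prime(y))| \ll h_\bu(e).
\end{equation*}
\end{enumerate}
\end{lemma}

\begin{proof}
On each member of a finite open cover of $Y$, the map $f$ is given by forms of equal degree without common zeros. We can take their coefficients in $\IZ[t_1,\dots,t_s]$. Thus (a) follows from \eqref{equation:height}, \eqref{equation:coefficients}, and the triangle inequality.

In (b), the two maps are given by sections $f_i$ and $f_j^\prime$ of one line bundle. Its section ring is a finite module over the $F$-algebra generated by the $f_i$. Hence each $f_j^\prime$ satisfies a monic homogeneous equation whose coefficients are forms in the $f_i$. After multiplying all $f_j^\prime$ by one non-zero element of $F$, these forms have coefficients in $\IZ[t_1,\dots,t_s]$. The usual bound for the roots of a monic polynomial gives
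\begin{equation*}
\log \Vert (f_j^\prime(y))_j \Vert_v \leq \log \Vert (f_i(y))_i \Vert_v + c \log \Vert e \Vert_v
\end{equation*}
with $c$ independent of $v$ and $y$. Integrate, and then exchange $f$ and $f^\prime$.
\end{proof}

We often use the symmetry of intersection numbers in the following way. If $h_\bu(y) \leq c\, h_\bu(z)$ for every polarization $\bu$, then an entry $y$ of any intersection number can be replaced by $z$ at the cost of a factor $c$.

\subsection{N\'eron-Tate heights and volumes}
Let $A$ be an abelian variety over $F$, and let $\iota: A \hookrightarrow \IP^N_F$ be a closed immersion such that $L=\iota^\ast \caO(1)$ is symmetric. By the theorem of the cube and Lemma \ref{lemma:functoriality} (b), the function $h_\bu \circ \iota$ satisfies the parallelogram law up to an error $\ll h_\bu(e)$. Tate's limit argument yields a non-negative quadratic form $\hhat_\bu$ on $A(F)$ with
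\begin{equation}
\label{equation:tate}
|h_\bu(\iota(y)) - \hhat_\bu(y)| \leq c_3 h_\bu(e)
\end{equation}
for all $y \in A(F)$ and all $\bu$. It follows that $\hhat_\bu(y) \ll_y h_\bu(e)$ and
\begin{equation}
\label{equation:growth}
h_\bu(\iota(ny)) \ll_y n^2 h_\bu(e)
\end{equation}
for all integers $n \geq 1$. Therefore an intersection number with $j$ entries of the form $\iota(ny)$ and all other entries fixed is $O(n^{2j})$ as $n \rightarrow \infty$.

\begin{lemma}
\label{lemma:bracket}
For $y_0,\dots,y_d \in A(F)$, the limits
\begin{align*}
[y_0,\dots,y_d] &= \lim_{n \rightarrow \infty} n^{-2(d+1)} \langle \iota(ny_0),\dots,\iota(ny_d) \rangle \\
&= \lim_{n \rightarrow \infty} n^{-2d}\, \hhat_{(\iota(ny_1),\dots,\iota(ny_d))}(y_0)
\end{align*}
exist and agree. The resulting function is symmetric, and it is a non-negative quadratic form in each variable.
\end{lemma}

\begin{proof}
Consider $(n_0 \cdots n_d)^{-2} \langle \iota(n_0y_0),\dots,\iota(n_dy_d) \rangle$ for positive integers $n_0,\dots,n_d$. By \eqref{equation:tate} and \eqref{equation:growth}, increasing $n_i$ changes this quantity by $O(n_i^{-2})$, uniformly in the other $n_j$. So it converges as $\min_i n_i \rightarrow \infty$. The two displayed limits are obtained by setting all $n_i$ equal and by letting $n_0 \rightarrow \infty$ first. The first shows symmetry, and the second shows the last assertion.
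\end{proof}

For $\sigma \in A(F)$, we set
\begin{equation*}
\vol(\sigma) = [\sigma,\dots,\sigma], \qquad \delta(\sigma) = \limsup_{n \rightarrow \infty} n^{-2d} \langle e, \iota(n\sigma),\dots,\iota(n\sigma) \rangle.
\end{equation*}
Both numbers are finite. If $d=0$, then $\vol(\sigma)$ is the N\'eron-Tate height of $\sigma$ up to normalization. If $d=1$, then $\delta = \hhat_{(e)}$ is a quadratic form.

Let $f$ be a homomorphism from $A$ to another abelian variety, embedded in the same manner. Lemma \ref{lemma:functoriality} (a) and \eqref{equation:growth} give
\begin{equation}
\label{equation:homomorphism}
\vol(f(\sigma)) \ll_f \vol(\sigma).
\end{equation}
In particular, bigness does not depend on $\iota$. It is also unaffected by finite extensions of $F$ and by passing to a positive multiple of $\sigma$.

\subsection{A height inequality}
Now let $F=K(X)$, with $A \rightarrow X$ as in the introduction. Replacing the given line bundle by a power and shrinking $X$, we can assume that $\hhat$ belongs to $L$, that $\iota$ extends to a closed immersion $A \hookrightarrow \IP^N_X$, and that the $t_i$ are regular on $X$. We write $h_{\mathrm{FS}}$ for the absolute Fubini-Study height on projective spaces and set $H(x) = h_{\mathrm{FS}}(e(x))$. Then $H(x) \geq \log 2$. After shrinking $X$ again, we have
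\begin{equation}
\label{equation:silverman}
\max\{1,h(x)\} \ll H(x) \quad \text{and} \quad |h_{\mathrm{FS}}(\iota(y)) - \hhat(y)| \leq c_4 H(x)
\end{equation}
for all $x \in X(\IQbar)$ and $y \in A_x(\IQbar)$. The first estimate holds because the $t_i$ generate $F$. The second is the Silverman-Tate estimate \cite[Theorem A]{Silverman}.

\begin{lemma}
\label{lemma:inequality}
Let $\sigma$ be a section, and let $\lambda>0$ satisfy $(d+1)\lambda \delta(\sigma)<\vol(\sigma)$. Then $\hhat(\sigma(x)) \geq \lambda H(x)$ for all $\IQbar$-points $x$ of a dense open subset of $X$.
\end{lemma}

\begin{proof}
We use Yuan's theorem \cite[Theorem 2.2]{Yuan}: if $\overline{M}$ and $\overline{N}$ are nef hermitian line bundles on a model and $\overline{M}^{d+1} > (d+1) \overline{M}^d \cdot \overline{N}$, then a positive multiple of $\overline{M}-\overline{N}$ has a non-zero section of supremum norm at most $1$. (The reference treats ample bundles. The nef case follows by adding the same small ample $\IQ$-bundle to both.)

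Choose $\lambda^\prime>\lambda$ that still satisfies the hypothesis. Set $q = \lfloor \lambda^\prime n^2 \rfloor$, $\overline{M} = \iota(n\sigma)^\ast \overline{\caO}(1)$, and $\overline{N} = q \cdot e^\ast \overline{\caO}(1)$. Yuan's condition holds for large $n$. Outside the divisor of the resulting section, we have $h_{\mathrm{FS}}(\iota(n\sigma(x))) \geq q H(x)$. By \eqref{equation:silverman}, this gives $\hhat(\sigma(x)) \geq n^{-2}(q-c_4)H(x)$. For large $n$, the right-hand side is at least $\lambda H(x)$.
\end{proof}

\section{Determinants at an unlikely place}
\label{section:local}

Let $A$ be an abelian variety of dimension $g \geq 1$ over $F$, with $\iota$ and $L$ as above. Let $w$ be a divisorial valuation with valuation ring $R$ and residue field $k$ at which $A$ has semistable reduction. We write $G$ for the identity component of the N\'eron model over $R$ and $B$ for the abelian part of $G_k$.

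\textit{In this section, $\Lambda \subseteq G(R)$ is a subgroup whose image in $B$ has a Zariski closure of dimension less than $g$. Constants may depend on all of these data.}

Choose $\ell \in \{2,3\}$ invertible in $k$, and fix an isomorphism $[\ell]^\ast L \cong L^{\otimes \ell^2}$ over $F$. Over $A(\IC_w)$, the bundle $L$ has a canonical metric $\Vert \cdot \Vert$. It is continuous, differs from the standard metric by a bounded factor, and makes the chosen isomorphism an isometry \cite[Theorem 2.2]{Zhang95}. Let $x_0,\dots,x_N \in H^0(A,L)$ be the coordinates of $\iota$, and regard $x_i^{(n)} = [\ell^n]^\ast x_i$ as a section of $L^{\otimes \ell^{2n}}$. There is a constant $c_5 \geq 1$ such that
\begin{equation}
\label{equation:metric}
c_5^{-1} \leq \max_i \Vert x_i^{(n)}(y) \Vert \leq c_5
\end{equation}
for all $n \geq 0$ and all $y \in A(\IC_w)$.

We set $V_m = H^0(A_{\IC_w}, L^{\otimes m})$. For $f \in V_m$ and $T \subseteq A(\IC_w)$, we write $\Vert f \Vert_T = \sup_{y \in T} \Vert f(y) \Vert$. If $T = A(\IC_w)$, we write $\Vert f \Vert_{\sup}$.

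\begin{lemma}
\label{lemma:thin}
There exist $m_0 \geq 1$ and $P \in V_{m_0}$ with $\Vert P \Vert_\Lambda < \Vert P \Vert_{\sup}$.
\end{lemma}

\begin{proof}
Let $B^\prime \subseteq B$ be the Zariski closure of the image of $\Lambda$, and let $Z \subseteq G_k$ be its preimage. The torus of $G_k$ has dimension $g - \dim(B)$, and
\begin{equation*}
g - \dim(B) + 2\dim(B^\prime) \leq g + \dim(B^\prime) \leq 2g-1.
\end{equation*}
Thus $Z$ has $O(\ell^{(2g-1)j})$ geometric points killed by $\ell^j$. Fix $j$ such that their number is less than $\ell^{2gj}$.

Let $F^\prime = F(A[\ell^j]) \subset \IC_w$. Write $R^\prime$ for its valuation ring, $\varpi$ for a uniformizer, and $\mathcal{N}$ for the N\'eron model over $R^\prime$. The base change $Z^\prime$ of $Z$ is a closed subgroup of the special fiber of $\mathcal{N}$. The points of $A[\ell^j]$ have distinct reductions, so one of them, say $\tau$, does not reduce into $Z^\prime$. Hence all points of $\Lambda$ reduce into $Z^\prime$, and no point of $\Lambda + \tau$ does.

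Choose an immersion $\mathcal{N} \hookrightarrow \IP^M_{R^\prime}$. The closure of $Z^\prime$ in $\IP^M_{R^\prime}$ meets $\mathcal{N}$ only in $Z^\prime$. It is cut out by finitely many forms $p_i$ of a common degree $a$ with coefficients in $R^\prime$. Let $q_i$ run through the monomials of degree $a$. In primitive coordinates of a point of $\mathcal{N}(R^\prime) = A(F^\prime)$, we have $\max_i |q_i|_w = 1$. Moreover, $\max_i |p_i|_w$ is at most $|\varpi|_w$ if the point reduces into $Z^\prime$, and it equals $1$ otherwise.

Take a multiple $m_0$ of $\ell^{2j}$ so large that $L^{\otimes m_0} \otimes \caO_{\IP^M}(-a)$ is globally generated on $A_{F^\prime}$. Multiply all $p_i$ and all $q_i$ by each member of a finite generating set of sections. This produces finite families $(P_i)$ and $(Q_i)$ in $V_{m_0}$, the second without common zeros, such that
\begin{align}
\max_i \Vert P_i(y) \Vert &\leq |\varpi|_w \max_i \Vert Q_i(y) \Vert && \text{for } y \in \Lambda, \label{equation:small} \\
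\max_i \Vert P_i(y) \Vert &= \max_i \Vert Q_i(y) \Vert && \text{for } y \in \Lambda + \tau. \label{equation:large}
\end{align}

Suppose that $\Vert f \Vert_\Lambda = \Vert f \Vert_{\sup}$ for all $f \in V_{m_0}$. The metrized bundle $L^{\otimes m_0}$ is a pullback along $[\ell^j]$, so translation by $\tau$ lifts to an isometry of it. Therefore $\Vert f \Vert_{\Lambda+\tau} = \Vert f \Vert_{\sup}$ for all $f \in V_{m_0}$ as well. Taking suprema in \eqref{equation:large} and \eqref{equation:small}, we get
\begin{equation*}
0<\max_i \Vert Q_i \Vert_{\sup} = \max_i \Vert P_i \Vert_{\sup} \leq |\varpi|_w \max_i \Vert Q_i \Vert_{\sup}.
\end{equation*}
This is impossible because $|\varpi|_w<1$.
\end{proof}

From this single section, we next obtain a subspace of $V_m$ of positive relative dimension whose elements are exponentially small on $\Lambda$. This bounds all interpolation determinants.

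\begin{lemma}
\label{lemma:determinant}
There is a constant $c_6>0$ with the following property. Let $m$ be sufficiently large and $r = \dim(V_m)$. For all $f_1,\dots,f_r \in V_m$ and all $y_1,\dots,y_r \in \Lambda$, we have
\begin{equation*}
\Vert \det (f_i(y_j))_{i,j} \Vert \leq \exp(-c_6 m r) \prod_{i=1}^r \Vert f_i \Vert_{\sup}.
\end{equation*}
Here, the determinant lies in the tensor product of the fibers of $L^{\otimes m}$ at the $y_j$.
\end{lemma}

\begin{proof}
Rescale the section $P$ of Lemma \ref{lemma:thin} so that $\Vert P \Vert_\Lambda \leq \theta$ for some $\theta \in (0,1)$ and $\Vert P(y_0) \Vert > 1$ for some $y_0 \in A(\IC_w)$. Choose $z_0,\dots,z_g \in V_1$ such that $\Vert z_0(y_0) \Vert>1$ and $z_1/z_0,\dots,z_g/z_0$ are local parameters at $y_0$. By the inverse function theorem, there is a neighborhood $T$ of $y_0$ on which $\Vert P \Vert \geq 1$ and $\Vert z_0 \Vert \geq 1$, and which these parameters map onto a closed polydisc around the origin. After rescaling $z_1,\dots,z_g$, it is the unit polydisc.

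Let $Q$ be a form of degree $b$ in $g+1$ variables, and let $|Q|$ be the largest absolute value of its coefficients. By the maximum principle on the unit polydisc,
\begin{equation*}
|Q| \leq \Vert Q(z_0,\dots,z_g) \Vert_T \quad \text{and} \quad \Vert Q(z_0,\dots,z_g) \Vert_{\sup} \leq c_7^b |Q|,
\end{equation*}
where $c_7 = \max_i \Vert z_i \Vert_{\sup}$.

Fix a small $\eta>0$ and write $m = a m_0 + b$ with $\eta m \leq b < \eta m + m_0$. Let $W \subseteq V_m$ consist of the sections $f = P^a Q(z_0,\dots,z_g)$ with $Q$ of degree $b$. They satisfy $|Q| \leq \Vert f \Vert_{\sup}$. If $\eta$ is small enough and $m$ is large, it follows that
\begin{equation}
\label{equation:subspace}
\Vert f \Vert_\Lambda \leq \theta^a c_7^b |Q| \leq \exp(-c_8 m) \Vert f \Vert_{\sup} \quad \text{for all } f \in W.
\end{equation}
Furthermore, $\dim(W) = \binom{b+g}{g}$ and $r = m^g \dim(V_1)$. So $\dim(W) \geq c_9 r$.

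Let $\alpha>1$. There is a basis $v_1,\dots,v_r$ of $V_m$ that begins with a basis of $W$ and satisfies
\begin{equation*}
\max_i |a_i|_w \Vert v_i \Vert_{\sup} \leq \alpha \Big\Vert \sum_i a_i v_i \Big\Vert_{\sup}
\end{equation*}
for all $a_i \in \IC_w$. To construct it, choose each vector so that its norm is sufficiently close to its distance from the span of the preceding ones. The matrix expressing the $f_i$ in this basis has a determinant of absolute value at most $\alpha^r \prod_i \Vert f_i \Vert_{\sup} / \prod_i \Vert v_i \Vert_{\sup}$. On the other hand, \eqref{equation:subspace} and the ultrametric inequality give
\begin{equation*}
\Vert \det (v_i(y_j))_{i,j} \Vert \leq \exp(-c_8 m \dim(W)) \prod_i \Vert v_i \Vert_{\sup}.
\end{equation*}
Multiplying the two bounds and letting $\alpha \rightarrow 1$, we obtain the lemma with $c_6 = c_8c_9$.
\end{proof}

\section{Proof of Theorem \ref{theorem:main}}
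\label{section:main}

We keep the notation and the assumption on $\Lambda$ from Section \ref{section:local}, and we suppose that $d \geq 1$. For $\sigma \in G(R)$, we write $\sigma^\prime$ for its image in $B(k)$.

\subsection{The product formula}
The next lemma bounds the weight of $w$ in terms of N\'eron-Tate heights. It is important that the finite set $\Sigma_0$ is chosen before the polarization.

\begin{lemma}
\label{lemma:weight}
Let $\Sigma \subseteq \Lambda$ be Zariski-dense in $A$, and let $\varepsilon>0$. There is a finite subset $\Sigma_0 \subseteq \Sigma$ such that every polarization $\bu$ of $F$ satisfies
\begin{equation*}
\frac{c_6}{2} \, \mu_\bu(w) \leq \max_{y \in \Sigma_0} \hhat_\bu(y) + \varepsilon h_\bu(e).
\end{equation*}
\end{lemma}

\begin{proof}
Choose $n$ so large that $D = \ell^{2n}+1$ satisfies $4 \log c_5 \leq c_6 D/2$ and $2c_3 \leq \varepsilon D$. The map $(\iota, \iota \circ [\ell^n]): A \rightarrow \IP^N_F \times \IP^N_F$ is a closed immersion. Let $b$ be large and set $m=bD$. By Serre vanishing, the monomials of bidegree $(b,b)$ in the $x_i$ and the $x_i^{(n)}$ span $H^0(A,L^{\otimes m})$. Choose a basis $f_1,\dots,f_r$ among them.

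No non-zero section vanishes on $\Sigma$. Hence there is a set $\Sigma_0 = \{y_1,\dots,y_r\} \subseteq \Sigma$ with $\det(f_i(y_j)) \neq 0$. Trivialize the fibers of $L$ at the $y_j$ over $F$. The determinant becomes an element $\Delta \in F^\times$. We also obtain coordinate vectors $x(y_j)$ and $x^{(n)}(y_j)$ in $F^{N+1}$ for the points $\iota(y_j)$ and $\iota(\ell^n y_j)$. For each place $v$, set
\begin{equation*}
\Delta_v = |\Delta|_v \prod_{j=1}^r \Vert x(y_j) \Vert_v^{-b} \, \Vert x^{(n)}(y_j) \Vert_v^{-b}.
\end{equation*}
Hadamard's inequality and its ultrametric analogue show that $\Delta_v \leq 1$ for all $v$.

At the place $w$, we can compute $\Delta_w$ with the canonical metric, since the trivializations cancel. By \eqref{equation:metric}, we have $\Vert f_i \Vert_{\sup} \leq c_5^{2b}$, and the product over $j$ is then at most $c_5^{2br}$. Lemma \ref{lemma:determinant} yields
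\begin{equation*}
\log \Delta_w \leq -c_6 m r + 4br \log c_5 \leq -c_6 m r/2.
\end{equation*}
We integrate $-\log \Delta_v$ and use the product formula, \eqref{equation:height}, and \eqref{equation:tate}. This gives
\begin{align*}
\frac{c_6 m r}{2} \mu_\bu(w) &\leq b \sum_{j=1}^r \big( h_\bu(\iota(y_j)) + h_\bu(\iota(\ell^n y_j)) \big) \\
&\leq br \Big( D \max_j \hhat_\bu(y_j) + 2c_3 h_\bu(e) \Big).
\end{align*}
Division by $mr = brD$ completes the proof.
\end{proof}

\subsection{The choice of polarization}
We now polarize $F$ by large multiples of a point $\sigma \in G(R)$. To define volumes over $k$, we fix an immersion $\iota^\prime$ of $B$ by a symmetric line bundle and a point $e^\prime$ over $k$ analogous to $e$.

\begin{proposition}
\label{proposition:volume}
There is a constant $c_{10}>0$ with the following property. For every Zariski-dense subset $\Sigma$ of $A$ contained in $\Lambda$ and every $\varepsilon>0$, there is a finite subset $\Sigma_0 \subseteq \Sigma$ such that
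\begin{equation}
\label{equation:volume}
c_{10} \vol(\sigma^\prime) \leq \max_{y \in \Sigma_0} \, [y,\sigma,\dots,\sigma] + \varepsilon \delta(\sigma)
\end{equation}
for all $\sigma \in G(R)$.
\end{proposition}

\begin{proof}
Choose an immersion $\kappa: G \hookrightarrow \IP^M_R$ and an $F$-point $\widetilde{e}$ of projective space that reduces to $e^\prime$. For $\sigma \in G(R)$ and $n \geq 1$, set
\begin{equation*}
u_n = \kappa(n\sigma) \otimes \widetilde{e}, \qquad v_n = \iota(n\sigma) \otimes e.
\end{equation*}
Consider the polarizations $\bu_n = (u_n,\dots,u_n)$ and $\mathbf{v}_n = (v_n,\dots,v_n)$. The constants $c_{11}$ and $c_{12}$ below are independent of $\sigma$, $n$, $\Sigma$, and $\varepsilon$.

First, we bound the weight of $w$ from below. The reduction of $u_n$ is $\overline{u}_n = \kappa(n\overline{\sigma}) \otimes e^\prime$, where $\overline{\sigma} \in G(k)$ is the reduction of $\sigma$. Apply Lemma \ref{lemma:functoriality} (a) over $k$ to the composite of $G_k \rightarrow B$ with $\iota^\prime$. For every polarization of $k$, it bounds the height of $\iota^\prime(n\sigma^\prime)$ by a constant times the height of $\overline{u}_n$. Using this in each of the $d$ entries of \eqref{equation:weight}, we get
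\begin{equation*}
\mu_{\bu_n}(w) \geq c_{11} \langle \iota^\prime(n\sigma^\prime),\dots,\iota^\prime(n\sigma^\prime) \rangle.
\end{equation*}
The models of $k$ have dimension $d$. Therefore
\begin{equation}
\label{equation:lower}
\liminf_{n \rightarrow \infty} n^{-2d} \mu_{\bu_n}(w) \geq c_{11} \vol(\sigma^\prime).
\end{equation}

Next, we bound the heights from above. Apply Lemma \ref{lemma:functoriality} (a) over $F$ to $\kappa \circ \iota^{-1}$. For every polarization of $F$, it bounds the height of $u_n$ by a constant times the height of $v_n$. Replacing entries one at a time, we obtain $h_{\bu_n} \leq c_{12} h_{\mathbf{v}_n}$, and hence $\hhat_{\bu_n} \leq c_{12} \hhat_{\mathbf{v}_n}$. Expand $\hhat_{\mathbf{v}_n}(y)$ and $h_{\mathbf{v}_n}(e)$ by additivity in the $d$ entries $v_n$. By \eqref{equation:growth}, each term in which one of these entries becomes $e$ is $O(n^{2d-2})$ for fixed $y$ and $\sigma$. Lemma \ref{lemma:bracket} thus gives
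\begin{align}
\limsup_{n \rightarrow \infty} n^{-2d}\, \hhat_{\bu_n}(y) &\leq c_{12} [y,\sigma,\dots,\sigma], \label{equation:upper1} \\
\limsup_{n \rightarrow \infty} n^{-2d} h_{\bu_n}(e) &\leq c_{12} \delta(\sigma). \label{equation:upper2}
\end{align}

Take $\Sigma_0$ from Lemma \ref{lemma:weight} and apply that lemma to $\bu_n$. Dividing by $n^{2d}$ and using \eqref{equation:lower}, \eqref{equation:upper1}, and \eqref{equation:upper2}, we obtain \eqref{equation:volume} with $c_{10} = c_6c_{11}/(2c_{12})$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:main}]
After extending $F$ and passing to a multiple of $\sigma \in A(F)$, we can assume that $A$ is semistable at $w$, that $\sigma \in G(R)$, and that $\sigma^\prime$ is its image in $B(k)$.

We first reduce to the case where $\IZ\sigma$ is Zariski-dense. Let $A_1$ be the identity component of its Zariski closure. It is an abelian subvariety and is semistable at $w$. Passing to a further multiple, we can assume that $\sigma$ lies in $A_1$ and reduces into the identity component of its N\'eron model. By Poincar\'e reducibility, there is a homomorphism $A \rightarrow A_1$ whose restriction to $A_1$ is multiplication by a positive integer. This map and the inclusion induce homomorphisms between the abelian parts of the special fibers, with the same composite. By \eqref{equation:homomorphism}, replacing $A$ by $A_1$ affects neither the bigness of $\sigma$ nor that of $\sigma^\prime$. It does not change $\rho(\sigma)$ or $\rho(\sigma^\prime)$ either.

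We can therefore assume $\rho(\sigma^\prime)<\rho(\sigma) = g$. Proposition \ref{proposition:volume} then applies with $\Sigma = \Lambda = \IZ\sigma$. Suppose that $\vol(\sigma)=0$. By Lemma \ref{lemma:bracket},
\begin{equation*}
[j\sigma,\sigma,\dots,\sigma] = j^2 \vol(\sigma) = 0
\end{equation*}
for every integer $j$. So \eqref{equation:volume} becomes $c_{10}\vol(\sigma^\prime) \leq \varepsilon \delta(\sigma)$ for every $\varepsilon>0$. This contradicts the bigness of $\sigma^\prime$.
\end{proof}

\section{Proof of Theorems \ref{theorem:rbc}, \ref{theorem:criteria}, and \ref{theorem:zhang}}
\label{section:applications}

We return to the notation of the introduction and enlarge $K$ whenever convenient.

\begin{proof}[Proof of Theorem \ref{theorem:rbc}]
The point $\sigma_0$ is defined over a global field and has positive height, so it is big. By Theorem \ref{theorem:main}, the points $\sigma_1,\dots,\sigma_d$ are big as well. Lemma \ref{lemma:inequality} and the first estimate in \eqref{equation:silverman} now give \eqref{equation:gap}.
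\end{proof}

\begin{proof}[Proof of Theorem \ref{theorem:criteria}]
As in the preceding proof, it suffices to show that $\sigma$ is big.

(a) Let $k_i$ be the function field of $Y_i$, and let $\sigma_i \in B_i(k_i)$ be the image of $\sigma$. We show by induction on $i$ that $\sigma$ generates a Zariski-dense subgroup of $G_{k_i}$ and that $\sigma_i$ is big. For $i=0$, the first claim is a hypothesis. As $B_0 \neq 0$, it implies that $\sigma_0$ is a non-torsion point over a number field, which is the second claim.

Let $i \geq 1$. Choose a prime divisor above $Y_{i-1}$ on the normalization of $Y_i$. Let $R$ be its local ring and $k$ the residue field, a finite extension of $k_{i-1}$. Suppose that the multiples of $\sigma$ lie in a closed subset of $G_{k_i}$ of dimension less than $g$. Its closure in $G_R$ then has a special fiber of dimension less than $g$, contrary to the induction hypothesis. This proves the first claim. In particular,
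\begin{equation*}
\rho(\sigma_{i-1}) = \dim(B_{i-1}) < \dim(B_i) = \rho(\sigma_i).
\end{equation*}
The maximal torus of $G_{k_i}$ extends to a closed subtorus of $G_R$ by \cite[Proposition I.2.9]{FC}. The quotient is a semiabelian scheme with generic fiber $B_i$, and its special fiber has abelian part $(B_{i-1})_k$. Thus $\sigma_{i-1}$, viewed over $k$, is an unlikely specialization of $\sigma_i$. Theorem \ref{theorem:main} gives the second claim.

(b) At a point above $x_0$ on the normalization of $X$, the section $\sigma$ specializes to $\sigma(x_0)$. This specialization is unlikely and big, so Theorem \ref{theorem:main} applies.

(c) Let $C_0$ be the given fiber. Its normalization has genus less than $g$. After a finite base change, $C$ is dominated near $C_0$ by a regular semistable model $C^\prime$ with the same generic fiber. One component of the special fiber of $C^\prime$ maps birationally onto $C_0$, and the others are contracted. The pullback of $M$ has degree zero on the former and is trivial on the latter.

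By \cite[Sections 9.2 and 9.5]{BLR}, the identity component of the N\'eron model is the relative $\Pic^0$ of $C^\prime$. The abelian part of its special fiber is the product of the Jacobians of the normalized components. So the specialization $\sigma^\prime$ has only one non-zero coordinate, the class of $M$ on the normalization of $C_0$. It is non-torsion, and $\rho(\sigma^\prime)<g$. It follows that $\sigma$ is non-torsion, and simplicity gives $\rho(\sigma)=g$. Theorem \ref{theorem:main} applies again.
\end{proof}

For the last theorem, we have to show that the volume is also positive on \textit{real} linear combinations of sections.

\begin{proof}[Proof of Theorem \ref{theorem:zhang}]
We may replace $X$ by a finite cover and $\Lambda$ by a subgroup of finite index. So we assume that $A$ is semistable at its degenerate places $w_1,\dots,w_p$ and that $\Lambda$ reduces into the identity components there. The abelian parts at these places have dimension less than $g$. Hence the assumption of Section \ref{section:local} holds at each $w_i$.

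Let $q_i(\sigma)$ be the volume of the specialization of $\sigma$ at $w_i$, which is a N\'eron-Tate height over a number field. By hypothesis, $\Lambda \otimes \IQ$ injects into the product of the Mordell-Weil groups of the abelian parts, tensored with $\IQ$. Therefore $q_1+\dots+q_p$ is positive definite on $\Lambda_\IR = \Lambda \otimes \IR$. By Lemma \ref{lemma:bracket}, the function $[y,\sigma]$ extends to a non-negative polynomial on $\Lambda_\IR \times \Lambda_\IR$ that is a quadratic form in each variable.

We claim that $[\sigma,\sigma]>0$ for every non-zero $\sigma \in \Lambda_\IR$. Suppose that $[\sigma,\sigma]=0$, and choose $i$ with $q_i(\sigma)>0$. The semipositive form $y \mapsto [y,\sigma]$ vanishes on the line $\IR\sigma$. Thus $[y,\sigma] \leq c_{13} \eta^2$ whenever $y$ has distance at most $\eta$ from this line.

For $\eta>0$, let $\Sigma$ be the set of points of $\Lambda$ within distance $\eta$ of $\IR\sigma$. It is infinite by Dirichlet's approximation theorem. By the Mordell-Lang theorem \cite{Faltings}, its Zariski closure in the generic fiber is a finite union of translates of abelian subvarieties. As the generic fiber is simple, $\Sigma$ is Zariski-dense.

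Apply Proposition \ref{proposition:volume} at $w_i$. Both sides of \eqref{equation:volume} are continuous and homogeneous of degree $2$ in the section, so the inequality extends from $\Lambda$ to $\Lambda_\IR$. We obtain
\begin{equation*}
c_{10} q_i(\sigma) \leq c_{13} \eta^2 + \varepsilon \delta(\sigma).
\end{equation*}
The constants $c_{10}$ and $c_{13}$ are independent of $\eta$ and $\varepsilon$. Letting both tend to zero gives a contradiction, which proves the claim.

By compactness of the unit sphere, $\vol(\sigma) \gg \Vert \sigma \Vert^4$ on $\Lambda$. We also have $\delta(\sigma) \ll \Vert \sigma \Vert^2$. For $x \in X(\IQbar)$, let $\nu_x$ be the seminorm on $\Lambda_\IR$ given by $\nu_x(\sigma)^2 = \hhat(\sigma(x))/H(x)$. Lemma \ref{lemma:inequality} provides a single constant $c_{14}>0$ such that each $\sigma \in \Lambda$ satisfies
\begin{equation}
\label{equation:net}
\nu_x(\sigma) \geq c_{14} \Vert \sigma \Vert
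\end{equation}
outside a finite set of points $x$, which may depend on $\sigma$. Applying \eqref{equation:silverman} to a basis of $\Lambda$, we also find $\nu_x \leq c_{15} \Vert \cdot \Vert$ for all but finitely many $x$.

Choose finitely many non-zero elements of $\Lambda$ whose normalizations come within $c_{14}/(2c_{15})$ of every point of the unit sphere. Let $E$ be a finite set outside which \eqref{equation:silverman} and the upper bound for $\nu_x$ hold, and outside which these elements satisfy \eqref{equation:net}. For $x \notin E$, the triangle inequality gives $\nu_x \geq (c_{14}/2) \Vert \cdot \Vert$ on all of $\Lambda_\IR$. Together with \eqref{equation:silverman}, this is the asserted inequality. It bounds all eigenvalues of the Gram matrix of a basis of $\Lambda$ at $x$ from below, and hence also the regulator.
\end{proof}

\end{document}
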